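\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Optimal smoothness of the potential for $L^p$ bounds on wave operators and for the dispersive estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how smooth a decaying potential in $\R^d$, $d\ge4$, has to be for the wave operators of $-\Delta+V$ to be bounded in $L^p$. Zero energy is assumed to be regular. The critical H\"older exponent is $(d-1)|1/2-1/p|-1$: above it the wave operators are bounded, and below it there are compactly supported counterexamples. For $p=1$ and $p=\infty$, the critical class $C^{(d-3)/2}$ is sufficient if and only if $d$ is odd.

The $L^1\to L^\infty$ dispersive estimate is proved for potentials of class $C^{(d-3)/2}$ in all dimensions, even and odd. By an example of Goldberg and Visan, this exponent cannot be lowered.
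\end{abstract}

\section{Introduction}

Let $H_0=-\Delta$ and $H=H_0+V$ act in $L^2(\R^d)$, $d\ge4$. The potential $V$ is real, and
\begin{equation}\label{hyp}
\jb{x}^{2d+7}V\in C^\alpha(\R^d),\qquad \jb{x}=(1+|x|^2)^{1/2},
\end{equation}
for some $\alpha\ge0$. Here $C^0$ stands for $L^\infty$. For a positive integer $\alpha$, the space $C^\alpha$ consists of functions with bounded continuous derivatives up to order $\alpha$, and for other $\alpha$ it is the H\"older space. We assume that zero is regular, i.e., it is neither an eigenvalue nor a resonance of $H$. The wave operators are the strong limits
\[
W_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}.
\]
They satisfy $f(H)P_{ac}=W_\pm f(H_0)W_\pm^*$, where $P_{ac}$ is the projection on the absolutely continuous subspace of $H$. Thus bounds for $W_\pm$ in $L^p$ transfer $L^{p'}\to L^p$ estimates from functions of $H_0$ to functions of $H$. An operator $A$ in $L^2$ is called bounded in $L^p$ if $\|Af\|_p\le C\|f\|_p$ for $f\in L^2\cap L^p$.

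When $d\ge4$, no amount of decay of $V$ guarantees these bounds for all $p$, and some smoothness is needed. Our main result says how much. Put
\[
\alpha_p=(d-1)\Big|\frac12-\frac1p\Big|-1,\qquad 1\le p\le\infty,
\]
so that $\alpha_1=\alpha_\infty=(d-3)/2$. Let
\begin{equation}\label{W1}
W_1=-i\int_{-\infty}^0e^{itH_0}Ve^{-itH_0}\,dt
\end{equation}
be the part of $W_-$ that is linear in $V$.

\begin{theorem}\label{main}
In Parts (a) and (b), let $V$ satisfy (\ref{hyp}) and let zero be regular.

(a) If $\alpha>\alpha_p-1/2$, then $W_--W_1$ is bounded in $L^p$. If $\alpha>\alpha_p$, then $W_\pm$ are bounded in $L^p$. If $\alpha>(d-4)/2$ and $\jb{x}V$ belongs to the Sobolev space $H^{(d-3)/2}$, then $W_\pm$ are bounded in $L^p$ for all $1\le p\le\infty$.

(b) If $\alpha=(d-3)/2$, then
\begin{equation}\label{disp}
\|e^{-itH}P_{ac}\|_{L^1\to L^\infty}\le C|t|^{-d/2},\qquad t\neq0.
\end{equation}

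(c) If $0\le\alpha<\alpha_p$, then there is a real compactly supported $V\in C^\alpha$ for which zero is regular and $W_\pm$ are not bounded in $L^p$.
\end{theorem}

\noindent{\bf Remark 1.} Let $\alpha=(d-3)/2$. If $d$ is odd, then (\ref{hyp}) implies that $\jb{x}V\in H^{\alpha}$, and $W_\pm$ are bounded in every $L^p$. If $d$ is even, they may be unbounded in $L^1$ and $L^\infty$, as shown in Section~\ref{App}. Thus, in even dimensions, Part (b) covers potentials for which (\ref{disp}) cannot be obtained from boundedness of the wave operators.

\medskip
\noindent{\bf Remark 2.} Without any smoothness ($\alpha=0$), the wave operators are bounded when $|1/2-1/p|<1/(d-1)$, and may be unbounded when $|1/2-1/p|>1/(d-1)$.

\medskip
\noindent{\bf Remark 3.} The case $\alpha=\alpha_p$, $1<p<\infty$, is not decided here. The decay rate $2d+7$ has not been optimized, and several of the papers cited below need less decay.

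\medskip
The value of $\alpha_p$ has the following informal explanation. A potential of size $N^{-\alpha}$ that oscillates with frequency of order $N$ can act as a weak parabolic mirror. It converts a spherical wave of frequency $N$ into a beam of angular width $1/N$, multiplying the $L^2$ norm by $N^{-1-\alpha}$. Far from the mirror, this concentration gives a factor $N^{(d-1)(1/2-1/p)}$ in the $L^p$ norm. The product is $N^{\alpha_p-\alpha}$.

We now compare the theorem with earlier work. Estimate (\ref{disp}) was proved by Journ\'e, Soffer and Sogge \cite{JSS} under assumptions that include $\widehat V\in L^1$. The $L^p$ theory of wave operators is due to Yajima \cite{Y}; see also \cite{FY}, \cite{EG2}, and \cite{B} for $d=3$. These papers require the Fourier transform of a weighted potential to belong to $L^{(d-1)/(d-2)}$ when $d\ge4$. For compactly supported $V\in C^\alpha$, this is guaranteed when
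\[
\alpha>\frac{d-3}2+\frac{d-3}{2(d-1)}.
\]

Goldberg and Visan \cite{GV} showed that (\ref{disp}) can fail when $\alpha<(d-3)/2$, which raised the question whether $\alpha=(d-3)/2$ is enough. Cardoso, Cuevas and Vodev proved (\ref{disp}) for $d=4,5$ and $\alpha>(d-3)/2$ in \cite{CCV1}, and with a logarithmic loss at the endpoint in \cite{CCV2}. Erdo\u{g}an and Green \cite{EG1} reached the endpoint for $d=5,7$, and Cheng, Huang, Huang and Zheng \cite{CHHZ} did so for all odd $d\ge5$. For the wave operators, Erdo\u{g}an, Goldberg and Green \cite{EGG} gave counterexamples when $p>2$ and $\alpha<(d-3)/2-d/p$. Part (c) shows that this exponent is not the critical one, since $\alpha_p=(d-3)/2-(d-1)/p$ for such $p$. To our knowledge, Parts (a) and (c) are new for every $d\ge4$, and Part (b) is new for every even $d\ge4$.

One step of the approach has an analogue in the paper of Koralov and Vainberg \cite{KV} on the heat equation with a compactly supported potential. In the region of large velocities they divide the fundamental solution by the free one and apply the Duhamel formula to the quotient. A change of variables then moves the velocity into the argument of the potential. This shows that an interaction costs one inverse power of the speed, and that the finer behavior of the quotient is controlled by the smoothness of the potential. Their limiting quotient is the amplitude of a distorted plane wave with imaginary momentum. We use the same amplitude for real momentum $\xi$. After a similar change of variables, derivatives in $\xi$ become derivatives of the potential, and this localizes the kernels of all the Born terms at once. This step is also related to the method of commuting vector fields \cite{Kl}. The representation of $W_1$ by reflections is Yajima's \cite{Y}, and the estimate at low energies is quoted from \cite{EG2}.

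\section{Proof of the main result}

Since $W_+$ is obtained from $W_-$ by complex conjugation, we consider only $W=W_-$. We write $A\lesssim B$ for $A\le CB$, and put $D=-i\nabla$, $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)dx$,
\[
s=\frac{d-3}2,\qquad m=\Big\lfloor\frac d2\Big\rfloor+1,\qquad \|U\|_*=\|\jb{x}^{2d+7}U\|_\infty .
\]
Note that $2m\ge d+1$ and $2d+7\ge4m+3$.

The letters $M,N$ denote integer powers of two, with $M\ge1$. Fix a real $\chi\in C_0^\infty((1/2,2))$ such that $\sum_N\chi(\lambda/N)^2=1$ for $\lambda>0$. Let $P_N=\chi(|D|/N)$ and $S_N=\sum_{N'\le N}P_{N'}^2$. The symbol of $S_N$ equals one for $|\xi|\le N$ and zero for $|\xi|\ge2N$. Put $V_1=S_1V$ and $V_M=P_M^2V$ for $M\ge2$. By (\ref{hyp}) and the Taylor formula,
\begin{equation}\label{LP}
\|S_MV\|_*\lesssim1,\qquad \|V-S_MV\|_*+\|V_M\|_*\lesssim M^{-\alpha}.
\end{equation}

For $\lambda>0$, let $R(\lambda)=(H-\lambda^2-i0)^{-1}$ and $R_0(\lambda)=(H_0-\lambda^2-i0)^{-1}$. The spectral density of $|D|$ is $E(\lambda)=\frac{\lambda}{\pi i}(R_0(\lambda)-R_0(\lambda)^*)$. We use four known facts.

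First, the limiting absorption principle (\cite{A}, \cite{JK}, \cite{J}) gives, for each $\lambda_0>0$,
\begin{equation}\label{LAP}
\|\jb{x}^{-j-1}\partial_\lambda^jR(\lambda)\jb{x}^{-j-1}\|_{2\to2}\lesssim\lambda^{-1},\qquad \lambda\ge\lambda_0,\quad 0\le j\le m+1,
\end{equation}
and the same bound for $R_0$. Second, by the expression for the kernel of $R_0$ through the Hankel function,
\begin{equation}\label{Hankel}
R_0(\lambda)(x,y)=\frac{e^{i\lambda r}\Phi(\lambda r)}{r^{d-2}},\quad r=|x-y|,\qquad |u^j\Phi^{(j)}(u)|\le C_j\jb{u}^{s}.
\end{equation}
Third, there is the stationary representation (see \cite{Y})
\begin{equation}\label{stat}
W=I-\int_0^\infty R_0(\lambda)\big(V-VR(\lambda)V\big)E(\lambda)\,d\lambda .
\end{equation}
Fourth, if $|V|\lesssim\jb{x}^{-\sigma}$ with $\sigma>d+4$ and zero is regular, then the wave operator cut off smoothly to a small neighborhood of zero energy is bounded in $L^p$ for all $1\le p\le\infty$. No smoothness of $V$ is needed for this \cite{EG2}. Thus we can fix $N_0\le1$ such that
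\begin{equation}\label{low}
\|WS_{N_0}\|_{p\to p}<\infty,\qquad 1\le p\le\infty.
\end{equation}

The Born terms are the multilinear expressions
\[
W_k[U_1,\dots,U_k]=(-1)^k\int_0^\infty R_0(\lambda)U_1\cdots R_0(\lambda)U_kE(\lambda)\,d\lambda,
\]
defined at first on functions $f$ with $\widehat f\in C_0^\infty(\R^d\setminus\{0\})$. We write $W_k[U]$ when all the $U_i$ equal $U$. The operator (\ref{W1}) is $W_1[V]$.

\medskip
\noindent{\it Proof of Part (a).} We begin with an estimate that uses no smoothness. It says that the kernels in question are concentrated where $|x|$ is close to $|y|$. Let
\[
\ell=\jb{x}+\jb{y},\qquad w(x,y)=\ell^{\,d-1}\jb{|x|-|y|}^2 .
\]
An operator $h$ will be called averaging (at scale $1/N$) if its kernel is bounded by $C_jN^d\jb{N(x-y)}^{-j}$ for every $j$. Examples are $\psi(D/N)$ with $\psi\in C_0^\infty$ and, since $V$ is bounded, $e^{-H/N^2}$ with $N\ge N_0$.

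\begin{lemma}\label{shell}
Let $N\ge N_0$ and $\zeta\in C_0^\infty((1/2,2))$. Suppose that
\[
\|\jb{x}^{2m+1}\partial_\lambda^jB(\lambda)\jb{x}^{2m+1}\|_{2\to2}\le b,\qquad N/2\le\lambda\le2N,\quad 0\le j\le m+1,
\]
and put $\Omega=\int\zeta(\lambda/N)R_0(\lambda)B(\lambda)E(\lambda)\,d\lambda$. Then $\|\Omega\|_{2\to2}\lesssim b/N$. If $h_1,h_2$ are averaging, then the kernel $K$ of $h_1\Omega h_2$ satisfies
\begin{equation}\label{wL2}
\sup_y\int w|K|^2dx+\sup_x\int w|K|^2dy\lesssim b^2N^{d-2}.
\end{equation}
Moreover,
\begin{equation}\label{crude}
\|h_1\Omega\|_{p\to p}\lesssim bN^{\alpha_p+1/2},\qquad 1\le p\le\infty.
\end{equation}
\end{lemma}

\begin{proof}
Let $Q=S_{4N}-S_{N/8}$. For $N/2\le\lambda\le2N$, the symbol of $R_0(\lambda)(I-Q)$ and all its derivatives in $\lambda$ and $\xi$ are $O(N^{-2})$. For the same $\lambda$, in the sense of distributions,
\begin{equation}\label{wave}
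R_0(\lambda)Q=\int_0^\infty e^{i\lambda t}\,\frac{\sin t|D|}{|D|}\,Q\,dt,\qquad
E(\lambda)=\frac1{2\pi}\int_{\R}e^{i\lambda t}e^{-it|D|}Q\,dt.
\end{equation}

Since $E(\lambda)\ge0$ and $\jb{x}^{-1}E(\lambda)\jb{x}^{-1}$ is bounded by (\ref{LAP}), we have $\|\jb{x}^{-1}E(\lambda)f\|_2^2\lesssim(E(\lambda)f,f)$. Hence
\begin{equation}\label{Kato}
\int_{N/8}^{8N}\|\jb{x}^{-1}E(\lambda)f\|_2^2\,d\lambda\lesssim\|f\|_2^2 .
\end{equation}
By the Plancherel theorem, this gives $\int\|\jb{x}^{-1}e^{it|D|}|D|^{-1}Qg\|_2^2dt\lesssim N^{-2}\|g\|_2^2$. Using (\ref{wave}), the Plancherel theorem again, and the bound on $R_0(I-Q)$, we obtain
\[
\int_{N/2}^{2N}\|\jb{x}^{-1}R_0(\lambda)^*g\|_2^2\,d\lambda\lesssim N^{-2}\|g\|_2^2 .
\]
Together with (\ref{Kato}), this shows that $|(\Omega f,g)|\lesssim bN^{-1}\|f\|_2\|g\|_2$.

The proof of (\ref{wL2}) uses a propagation estimate. For $\psi\in C_0^\infty(\R^d\setminus\{0\})$,
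\begin{equation}\label{Huy}
\|\jb{|x|-|t|}^me^{it|D|}\psi(D/N)g\|_2\lesssim\|\jb{x}^{2m}g\|_2 .
\end{equation}
To see this, apply $m$ times the identity
\[
(-\Delta_\xi-t^2)(e^{it|\xi|}\varphi)=-e^{it|\xi|}\Big(\Delta_\xi+2it\,\partial_{|\xi|}+it\,\frac{d-1}{|\xi|}\Big)\varphi .
\]
It gives $\|(|x|^2-t^2)^me^{it|D|}\psi(D/N)g\|_2\lesssim\jb{t}^m\|\jb{x}^{2m}g\|_2$. Since $\jb{|x|-|t|}\lesssim1+\big||x|^2-t^2\big|/\jb{t}$, estimate (\ref{Huy}) follows.

Now fix $y$, and define $f_\pm$ by
\[
R_0(\lambda)h_2\delta_y=e^{i\lambda|y|}f_+(\lambda),\qquad R_0(\lambda)^*h_2\delta_y=e^{-i\lambda|y|}f_-(\lambda).
\]
By (\ref{Hankel}), with $r=|z-y'|$,
\[
|\partial_\lambda^j(e^{-i\lambda|y|}R_0(\lambda)(z,y'))|\lesssim\jb{z}^j\jb{y-y'}^j\big(r^{2-d}+N^sr^{-(d-1)/2}\big).
\]
We integrate this against $|h_2(y',y)|$. The term $r^{2-d}$ gives at most a multiple of $(|z-y|+1/N)^{2-d}\le N^s|z-y|^{-(d-1)/2}$. Hence $|\partial_\lambda^jf_\pm|\lesssim N^s\jb{z}^j|z-y|^{-(d-1)/2}$. Since $2m>d$,
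\begin{equation}\label{fpm}
\|\jb{z}^{-2m-1}\partial_\lambda^jf_\pm\|_2\lesssim N^s\jb{y}^{-(d-1)/2},\qquad j\le m+1.
\end{equation}
Therefore $\Omega h_2\delta_y$ is a sum of two terms $\int e^{\pm i\lambda|y|}R_0(\lambda)F(\lambda)d\lambda$, where $F$ is supported in $(N/2,2N)$ and
\[
\|\jb{z}^{2m}\partial_\lambda^jF\|_2\lesssim\Lambda:=bN^{s+1}\jb{y}^{-(d-1)/2},\qquad j\le m+1.
\]

We estimate each term in the norm $\|\jb{|x|-|y|}^m\,\cdot\,\|_2$. In the part containing $I-Q$ we use $\jb{|x|-|y|}\lesssim\jb{x}\jb{y}$ and, if $|y|\ge1$, integrate by parts $m$ times in $\lambda$. This part is $O(N^{-1}\Lambda)$. By (\ref{wave}), the other part equals
\[
\int_0^\infty\frac{\sin t|D|}{|D|}\,Q\,G(t\pm|y|)\,dt,\qquad G(u)=\int e^{i\lambda u}F(\lambda)\,d\lambda .
\]
We have $\jb{|x|-|y|}\lesssim\jb{|x|-|t|}\jb{t\pm|y|}$. By (\ref{Huy}), the Cauchy--Schwarz inequality and the Plancherel theorem, the norm of this part is at most a multiple of
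\[
\frac1N\int\jb{u}^m\|\jb{z}^{2m}G(u)\|_2du\lesssim\frac1N\Big(\int\jb{u}^{2m+2}\|\jb{z}^{2m}G(u)\|_2^2du\Big)^{1/2}\lesssim N^{-1/2}\Lambda .
\]
The operator $h_1$ is bounded in this weighted norm. Since $w\lesssim\jb{y}^{d-1}\jb{|x|-|y|}^{2m}$ and $2s+1=d-2$, the first term in (\ref{wL2}) is estimated.

For the second term, write $\Omega^*h_1^*\delta_x=\int\bar\zeta(\lambda/N)E(\lambda)B(\lambda)^*R_0(\lambda)^*h_1^*\delta_x\,d\lambda$, and repeat the argument with (\ref{fpm}) and the second formula in (\ref{wave}). Now $\Lambda$ is smaller by a factor $N$ and the factor $|D|^{-1}$ is absent, so the bound is the same.

Finally, $\int w^{-1}dx$ and $\int w^{-1}dy$ are bounded. By (\ref{wL2}) and the Cauchy--Schwarz inequality, $h_1\Omega=h_1\Omega Q$ has norm $O(bN^{d/2-1})$ in $L^1$ and $L^\infty$. Interpolation with the $L^2$ bound gives (\ref{crude}).
\end{proof}

Next we use smoothness. Let $U_1,\dots,U_k$ have finite norms $\|U_i\|_*$ and Fourier transforms supported in $|q|\le2M$, where $1\le M\le N$. Then $\|\partial^\gamma U_i\|_*\lesssim M^{|\gamma|}\|U_i\|_*$. The kernel of $W_k[U_1,\dots,U_k]\zeta(|D|/N)$ is
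\begin{equation}\label{Kamp}
K(x,y)=(2\pi)^{-d}\int e^{i(x-y)\cdot\xi}\zeta(|\xi|/N)\,a(x,\xi)\,d\xi,
\end{equation}
where $a=a[U_1,\dots,U_k]$ is the $k$ times scattered wave divided by the incident one:
\[
a(x,\xi)=(-1)^k\int e^{i\xi\cdot(z_k-x)}\prod_{i=1}^kR_0(|\xi|)(z_{i-1},z_i)\,U_i(z_i)\,dz_1\cdots dz_k,\qquad z_0=x .
\]
The integral converges absolutely. For $r>0$ and a rotation $O$, the substitution $z_i=x+r^{-1}Oz_i'$ gives
\[
a[U_1,\dots,U_k](x,rO\xi)=r^{-2k}a[\widetilde U_1,\dots,\widetilde U_k](0,\xi),\qquad \widetilde U_i(z)=U_i(x+r^{-1}Oz).
\]
We differentiate this at $r=1$, $O=I$. For every antisymmetric matrix $T$,
\begin{align*}
\xi\cdot\nabla_\xi a&=-2ka-\sum_{i}a[U_1,\dots,(z-x)\cdot\nabla U_i,\dots,U_k],\\
T\xi\cdot\nabla_\xi a&=\sum_ia[U_1,\dots,T(z-x)\cdot\nabla U_i,\dots,U_k].
\end{align*}
Here $z$ is the argument of the potential, and the components of $x$ can be taken outside by linearity. Each $\partial/\partial\xi_j$ is a combination of the vector fields on the left, with smooth coefficients that are homogeneous of degree $-1$. Repeated integration by parts in (\ref{Kamp}) therefore gives, for $|\gamma|\le m$,
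\begin{equation}\label{key}
(x-y)^\gamma K(x,y)=N^{-|\gamma|}\sum x^\beta K'(x,y).
\end{equation}
The sum is finite, $|\beta|\le|\gamma|$, and each $K'$ is the kernel of an operator $W_k[U_1',\dots,U_k']\psi(D/N)$ with
\[
\psi\in C_0^\infty(1/2<|\xi|<2),\qquad U_i'=z^{\beta_i}\partial^{\gamma_i}U_i,\qquad \sum_i|\beta_i|\le|\gamma|,\quad\sum_i|\gamma_i|\le|\gamma| .
\]

\begin{lemma}\label{born}
For $k\ge2$ and $U_i$ as above,
\[
\|W_k[U_1,\dots,U_k]\zeta(|D|/N)\|_{p\to p}\lesssim N^{1/2-k}M^{1+\alpha_p}\prod_i\|U_i\|_* .
\]
\end{lemma}

\begin{proof}
Let $\|U_i\|_*=1$. Functions in the range of the operator with kernel $K'$ have frequencies at most $2N+2kM$, so this operator does not change when multiplied on the left by $S_{CN}$. Hence it has the form $\pm h_1\Omega h_2$ of Lemma~\ref{shell}, with $h_1=S_{CN}$, $h_2=\psi(D/N)$ and $B=U_1'R_0U_2'\cdots R_0U_k'$. We have $|U_i'|\lesssim M^{|\gamma_i|}\jb{z}^{-3m-3}$. By (\ref{LAP}), we can take $b=CN^{1-k}M^{|\gamma|}$.

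Put $\delta=M/N$. From (\ref{wL2}) and (\ref{key}) with $|\gamma|=0$ and $|\gamma|=m$,
\[
\int w\Big(1+\frac{|x-y|}{\delta\ell}\Big)^{2m}|K|^2dx\lesssim N^{d-2k}.
\]
On a sphere $|x|=r$, the functions $\ell$ and $w$ are constant. The part of this sphere inside any ball of radius $u$ has area $O(u^{d-1})$. Since $2m>d-1$,
\[
\int w^{-1}\Big(1+\frac{|x-y|}{\delta\ell}\Big)^{-2m}dx\lesssim\int_0^\infty\frac{(\delta\ell)^{d-1}\,dr}{\ell^{\,d-1}\jb{r-|y|}^2}\lesssim\delta^{d-1}.
\]
Thus $\int|K|dx\lesssim N^{d/2-k}\delta^{(d-1)/2}=N^{1/2-k}M^{(d-1)/2}$. The same argument applies to $\int|K|dy$, and the lemma follows for $p=1,\infty$. The norm in $L^2$ is $O(N^{-k})$ by Lemma~\ref{shell}. Interpolation completes the proof.
\end{proof}

For $k=1$ this argument loses a factor $N^{1/2}$, and we use Yajima's formula instead. Suppose that $\widehat U$ and $\nabla\widehat U$ decrease rapidly. The amplitude of $W_1[U]$ is
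\[
-(2\pi)^{-d}\int\frac{\widehat U(q)e^{iq\cdot x}\,dq}{|q|^2+2q\cdot\xi-i0}.
\]
Put $q=r\omega$, $|\omega|=1$, and use $(r+2\omega\cdot\xi-i0)^{-1}=i\int_0^\infty e^{-iu(r+2\omega\cdot\xi)}du$. With $\tau=x\cdot\omega-u$, we obtain
\begin{equation}\label{refl}
W_1[U]f(x)=-i(2\pi)^{-d}\iint_{\tau<x\cdot\omega}\kappa_U(\tau,\omega)f(\rho x)\,d\tau d\omega,
\end{equation}
where
\[
\kappa_U(\tau,\omega)=\int_0^\infty\widehat U(r\omega)r^{d-2}e^{ir\tau}dr,\qquad \rho x=x-2(x\cdot\omega-\tau)\omega .
\]
The map $\rho$ is a reflection and preserves all $L^p$ norms. By the Plancherel theorem in $\tau$ and the Hardy inequality for $\widehat U$,
\begin{equation}\label{Yaj}
\|W_1[U]\|_{p\to p}\lesssim\|\kappa_U\|_1\lesssim\|\jb{\tau}\kappa_U\|_2\lesssim\|U\|_{H^s}+\|xU\|_{H^s}.
\end{equation}

If, instead, $\|U\|_*<\infty$ and $\widehat U=0$ for $|q|<M/2$, then
\begin{equation}\label{ell}
\|W_1[U]S_N\|_{p\to p}\lesssim M^{-2}\|U\|_\infty,\qquad M\ge C_0N,
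\end{equation}
where $C_0$ is a large power of two. Indeed, in this case $W_1[U]S_N=-\sum_{j\ge0}H_0^{-j-1}UH_0^jS_N$. The operator $H_0^{-1}$ acts here on frequencies at least $M/4$, where its $L^p$ norm is $O(M^{-2})$. The operator $H_0$ acts on frequencies at most $2N$, where its norm is $O(N^2)$.

By (\ref{Yaj}), the norm of $W_1[V_M]$ in $L^1$ and $L^\infty$ is $O(M^s\|V_M\|_*)$. Its norm in $L^2$ is $O(M^{-1}\|V_M\|_*)$. For $M\le C_0$ this follows from (\ref{Yaj}). For larger $M$, use (\ref{ell}) with $N=M/C_0$, and apply Lemma~\ref{shell} to $W_1[V_M]P_N^2$ for $N>M/C_0$. Interpolation and (\ref{LP}) give $\|W_1[V_M]\|_{p\to p}\lesssim M^{\alpha_p-\alpha}$. Applying (\ref{ell}) to $V-S_{C_0N}V$, we get
\begin{equation}\label{first}
\|W_1S_N\|_{p\to p}\lesssim\sum_{1\le M\le C_0N}M^{\alpha_p-\alpha},\qquad N\ge1.
\end{equation}
The case $p=2$, $\alpha=0$ of this argument shows that $W_1[U]$ always extends to $L^2$, with
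\begin{equation}\label{W1L2}
\|W_1[U]\|_{2\to2}\lesssim\|U\|_* .
\end{equation}

Now let $W'=W-I-W_1$, and assume that $\alpha\ge\alpha_p-1/2+\varepsilon$ with $0<\varepsilon\le1/2$. We claim that
\begin{equation}\label{rem}
\|W'P_N\|_{p\to p}\lesssim N^{-\varepsilon},\qquad N\ge N_0.
\end{equation}
On the range of $P_N$ we have $HW=WH_0$ and $H_0W_1-W_1H_0=-V$, and so $HW'-W'H_0=-VW_1$. Differentiating $e^{-uH}W'e^{uH_0}P_N$ in $u$, we find
\begin{equation}\label{heat}
W'P_N=hW'\zeta(|D|/N)-\int_0^{N^{-2}}e^{-uH}VW_1S_{2N}\,e^{uH_0}P_N\,du,
\end{equation}
where $h=e^{-H/N^2}$ and $\zeta(\lambda)=e^{\lambda^2}\chi(\lambda)$. By (\ref{first}), the integral has norm $O(N^{-3/2})$.

For the finitely many $N<1$, the first term in (\ref{heat}) is bounded by (\ref{crude}) with $B=VRV$. Let $N\ge1$. By (\ref{stat}) and the resolvent identity, $W'$ is the sum of $W_2[V],\dots,W_d[V]$ and a remainder with $B=\pm(VR_0)^{d-1}VRV$. For the remainder, $b\lesssim N^{-d}$, and its contribution is $O(N^{-1})$ by (\ref{crude}). For $2\le k\le d$, write
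\begin{align*}
W_k[V]=W_k[S_1V]&+\sum_{2\le M\le N}\big(W_k[S_MV]-W_k[S_{M/2}V]\big)\\
&+\big(W_k[V]-W_k[S_NV]\big).
\end{align*}
By multilinearity, each difference is a sum of $k$ terms in which one of the potentials is $V_M$ or $V-S_NV$, respectively. We apply Lemma~\ref{born} to the first line, and (\ref{crude}) with $b\lesssim N^{1-k-\alpha}$ to the second. This gives
\[
\|hW_k[V]\zeta(|D|/N)\|_{p\to p}\lesssim N^{-3/2}\sum_{1\le M\le N}M^{1+\alpha_p-\alpha}\lesssim N^{-\varepsilon},
\]
and (\ref{rem}) is proved.

Since $W'=W'S_{N_0}+\sum_{N>N_0}W'P_N^2$, the first statement of Part (a) follows from (\ref{low}), (\ref{first}) and (\ref{rem}). If $\alpha>\alpha_p$, then (\ref{first}) is uniform in $N$. Thus $W_1$ is bounded in $L^p$, and so is $W$. Under the assumptions of the last statement, $\alpha>\alpha_p-1/2$ for all $p$. By (\ref{Yaj}), the operators $W_1[S_MV]$ are uniformly bounded in $L^p$. They converge to $W_1$ in $L^2$ by (\ref{LP}) and (\ref{W1L2}), so $W_1$ is bounded in $L^p$. Part (a) is proved.

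\medskip
\noindent{\it Proof of Part (b).} Now $\alpha=s$. By (\ref{LP}) and (\ref{Yaj}),
\begin{equation}\label{kM}
\|\jb{\tau}\kappa_{V_M}\|_2\lesssim1 .
\end{equation}
This is not summable in $M$. We will show that only $M$ close to $N$ matter at frequency $N$, and that only a few values of $N$ matter for given $t,x,y$.

Let $\nu$ be the finite measure $\jb{\tau}^{-2}d\tau d\omega$. For every interval $J\subset\R$,
\begin{equation}\label{dens}
\nu\{x\cdot\omega-\tau\in J\}\lesssim|J|/\jb{x}.
\end{equation}
For $|x|\le1$ this follows by integrating first in $\tau$. For $|x|>1$ we integrate first in $\omega$ and use the fact that a coordinate of $\omega$ has a bounded density.

The first step is the estimate
\begin{equation}\label{gain}
\|W_1[V_M]P_N\|_{\infty\to\infty}\lesssim(M/N)^{1/2},\qquad N\ge1.
\end{equation}
For $M>N$ it follows from (\ref{Yaj}) and (\ref{kM}). Let $\delta=M/N\le1$. Fix $x$, and put $\eta(y)=(1+|x-y|/(\delta\jb{x}))^{-1}$. If $K$ is the kernel of $W_1[V_M]P_N$, then (\ref{key}) with $k=|\gamma|=1$ gives
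\[
|K|\lesssim\eta\Big(|K|+M^{-1}\sum|K'|\Big).
\]
Here $K'$ is the kernel of $W_1[U']\psi(D/N)$, and $\|\jb{\tau}\kappa_{U'}\|_2\lesssim M$ by (\ref{Yaj}). Since $\delta\jb{x}\ge1/N$, we have $\eta(y)\le\eta(y')(1+N|y-y'|)$. Also, $|x-\rho x|=2|x\cdot\omega-\tau|$. Therefore, by (\ref{refl}) and (\ref{dens}),
\[
\int\eta|K'|\,dy\lesssim\iint|\kappa_{U'}|\,\eta(\rho x)\,d\tau d\omega\lesssim M\Big(\int\eta(\rho x)^2d\nu\Big)^{1/2}\lesssim M\delta^{1/2}.
\]
In the same way, $\int\eta|K|dy\lesssim\delta^{1/2}$. This proves (\ref{gain}).

We now write, with strong convergence in $L^2$,
\[
e^{-itH}P_{ac}=WS_1e^{-itH_0}(WS_2)^*+\sum_{N\ge2}WP_Ne^{-itH_0}(WP_N)^*.
\]
It suffices to bound the kernels of the partial sums by $C|t|^{-d/2}$. The first term satisfies this bound, since $WS_1$ and $WS_2$ are bounded in $L^\infty$ by Part (a) and (\ref{first}). Next,
\[
WP_N=P_N+A_N+Z_N,\qquad A_N=\sum_{M\le2C_0N}W_1[V_M]P_N .
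\]
By (\ref{gain}), $\|A_N\|_{\infty\to\infty}\lesssim1$. By (\ref{ell}) and (\ref{rem}), $\|Z_N\|_{\infty\to\infty}\lesssim N^{-1/2}$. Hence all the terms containing $Z_N$ can be summed. The terms $P_Ne^{-itH_0}P_N$ have partial sums $(S_N-S_1)e^{-itH_0}$, which also satisfy the bound. Up to taking adjoints and changing the sign of $t$, it remains to consider $A_Ne^{-itH_0}A_N^*$ and $A_Ne^{-itH_0}P_N$.

Let $g_N(x-y)$ be the kernel of $P_N^2e^{-itH_0}$, and let $\mu(u)=\min(u,1/u)$. We have $|g_N|\lesssim\min(N^d,|t|^{-d/2})$. Outside the set $\Gamma_N=\{N|t|/2\le|z|\le8N|t|\}$, the phase in the integral defining $g_N(z)$ is not stationary, and $|g_N|\lesssim N^d(N^2|t|)^{-d}$. Thus
\begin{equation}\label{gN}
|g_N(z)|\lesssim|t|^{-d/2}\big({\bf 1}_{\Gamma_N}(z)+\mu(N^2|t|)\big).
\end{equation}
By (\ref{refl}), (\ref{kM}) and the Cauchy--Schwarz inequality, the kernel $K_{M,M'}$ of $W_1[V_M]P_N^2e^{-itH_0}W_1[V_{M'}]^*$ satisfies
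\begin{equation}\label{KMM}
|K_{M,M'}(x,y)|\lesssim\Big(\iint|g_N(\rho x-\rho'y)|^2\,d\nu\,d\nu'\Big)^{1/2},
\end{equation}
where $\rho'$ and $\nu'$ refer to a second pair of variables $(\tau',\omega')$. We claim that
\begin{equation}\label{meas}
(\nu\times\nu')\{\rho x-\rho'y\in\Gamma_N\}\lesssim\mu(N|t|/\ell).
\end{equation}
Indeed, if $|\rho x-y'|\le u$, then $2|x\cdot\omega-\tau|$ differs from $|x-y'|$ by at most $u$. By (\ref{dens}), the left-hand side of (\ref{meas}) is $O(N|t|/\jb{x})$. By symmetry, it is also $O(N|t|/\jb{y})$. On the other hand, $|\rho x-\rho'y|\le\ell+2|\tau|+2|\tau'|$. If $N|t|\ge4\ell$, then $|\tau|+|\tau'|\ge N|t|/8$ on the set in (\ref{meas}), and its measure is $O(1/(N|t|))$. This proves the claim.

From (\ref{gN})--(\ref{meas}),
\[
|K_{M,M'}(x,y)|\lesssim|t|^{-d/2}e_N,\qquad e_N=\mu(N|t|/\ell)^{1/2}+\mu(N^2|t|).
\]
By (\ref{gain}), we also have $|K_{M,M'}|\lesssim|t|^{-d/2}(M/N)^{1/2}(M'/N)^{1/2}$. We take the geometric mean of the two bounds and sum over $M,M'\le2C_0N$. This shows that the kernel of $A_Ne^{-itH_0}A_N^*$ is $O(|t|^{-d/2}e_N^{1/2})$. The same holds for $A_Ne^{-itH_0}P_N$: replace $\rho'y$ by $y$, and use $|\rho x-y|=|x-\rho y|$ for the symmetry in the proof of (\ref{meas}). Since $\sum_Ne_N^{1/2}$ is bounded uniformly in $t,x,y$, Part (b) is proved.

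\medskip
\noindent{\it Proof of Part (c).} By increasing $\alpha$, we may assume that $\alpha_p-1/2<\alpha<\alpha_p$. It is enough to find a real compactly supported $V\in C^\alpha$ for which $W_1[V]$ is not bounded in $L^p$. Indeed, zero is regular for a small multiple of $V$, and then $W$ is not bounded by Part (a). Since $W_1^*=-W_1$ for real $V$, we may assume that $p>2$. By (\ref{W1L2}) and the uniform boundedness principle, it suffices to show that
\begin{equation}\label{sup}
\sup_U\frac{\|W_1[U]\|_{p\to p}}{\|U\|_{C^\alpha}}=\infty,
\end{equation}
where the supremum is over smooth $U$ supported in the unit ball. By linearity, $U$ may be complex.

Let $\varphi\not\equiv0$ be continuous with compact support in $(0,\infty)$, and put $f_L(x)=e^{iN|x|}\varphi(|x|/L)$. For $x\ne0$, let $\theta=x/|x|$ and $\theta'=\theta-2(\theta\cdot\omega)\omega$. Then $\rho(Lx)=L|x|\theta'+2\tau\omega$, and so $|\rho(Lx)|=L|x|-2\tau\,\theta\cdot\omega+o(1)$ as $L\to\infty$. By (\ref{refl}) and dominated convergence,
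\[
e^{-iNL|x|}\,(W_1[U]f_L)(Lx)\to c\,\varphi(|x|)X(\theta),
\]
where $c\ne0$ depends only on $d$, and
\[
X(\theta)=\int_{\theta\cdot\omega>0}\widehat U(N(\theta-\theta'))\,(2N\theta\cdot\omega)^{d-2}d\omega .
\]
By Fatou's lemma, $\|X\|_{L^p(S^{d-1})}\lesssim\|W_1[U]\|_{p\to p}$. The map $\omega\mapsto\theta'$ takes the hemisphere $\theta\cdot\omega>0$ onto the sphere without one point, and $d\theta'=2(2\theta\cdot\omega)^{d-2}d\omega$. Hence
\[
X(\theta)=\frac{N^{d-2}}2\int U(z)e^{-iN\theta\cdot z}\Psi(Nz)\,dz,\qquad \Psi(z)=\int_{S^{d-1}}e^{i\theta'\cdot z}d\theta'.
\]

The function $\Psi$ is real, and it is $O(|z|^{-(d-1)/2})$ together with all its derivatives. Its leading term at infinity is a multiple of $|z|^{-(d-1)/2}\cos(|z|-\pi(d-1)/4)$. Fix a nonzero radial $\psi\ge0$ in $C_0^\infty(1/2<|z|<1)$. Then
\begin{equation}\label{Psi}
\int\psi(z)\Psi(Nz)^2dz\gtrsim N^{1-d},\qquad N\ge1.
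\end{equation}
Fix a unit vector $\theta_0$ and take
\[
U(z)=N^{(d-1)/2}\psi(z)\Psi(Nz)e^{iN\theta_0\cdot z}.
\]
We have $\|U\|_{C^\alpha}\lesssim N^\alpha$. If $|\theta-\theta_0|\le1/N$, then ${\rm Re}\,e^{iN(\theta_0-\theta)\cdot z}\ge1/2$ on the support of $\psi$, and $|X(\theta)|\gtrsim N^{s}$ by (\ref{Psi}). Therefore
\[
\|W_1[U]\|_{p\to p}\gtrsim N^{s-(d-1)/p}=N^{\alpha_p}.
\]
Letting $N\to\infty$, we obtain (\ref{sup}). \qed

\section{Appendix}\label{App}

This section compares Parts (a) and (b) at the exponent $\alpha=s=(d-3)/2$. We show that, for even $d$, there is a real compactly supported $V\in C^s$ for which zero is regular and $W_\pm$ are unbounded in $L^1$ and $L^\infty$. By Part (b), estimate (\ref{disp}) holds for this potential. The reduction at the start of the proof of Part (c) applies, so it suffices to verify (\ref{sup}) for $\alpha=s$ and $p=\infty$.

With $\psi$ and $\Psi$ as above and signs $\epsilon_j=\pm1$, put
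\[
U(z)=\psi(z)\sum_{j=1}^n\epsilon_j2^j\Psi(2^jz).
\]
The $C^k$ norm of the $j$-th term is $O(2^{j(k-s)})$ for each integer $k\ge0$. Since $s$ is not an integer, $\|U\|_{C^s}$ is bounded uniformly in $n$ and in the signs.

The function $U$ is radial. Hence $\widehat U(r\omega)$ is a constant multiple of $\int U(z)\Psi(rz)dz$, and $\kappa_U$ does not depend on $\omega$. By (\ref{Psi}), the coefficient of $\epsilon_j$ in $2^{j(d-2)}\widehat U(2^j\omega)$ is bounded below by a positive constant. Averaging over the signs, we find a choice of them for which
\[
\sum_{j=1}^n|2^{j(d-2)}\widehat U(2^j\omega)|^2\gtrsim n .
\]

The Fourier transform of $\kappa_U$ in $\tau$ equals $2\pi r^{d-2}\widehat U(r\omega)$ for $r>0$ and vanishes for $r\le0$. Paley's inequality \cite{P} states that $\sum_{j\ge0}|c_{2^j}|^2\lesssim\|F\|_1^2$ for a $2\pi$-periodic function $F$ whose Fourier coefficients $c_k$ vanish for $k<0$. Applying it to the periodization of $\kappa_U$, we get $\|\kappa_U\|_1\gtrsim\sqrt n$.

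For fixed $x$, the map $(\tau,\omega)\mapsto\rho x$ is one-to-one on the set $\tau<x\cdot\omega$, since it defines polar coordinates centered at $x$. Thus there is no cancellation in (\ref{refl}), and
\[
\|W_1[U]\|_{\infty\to\infty}=(2\pi)^{-d}\sup_x\iint_{\tau<x\cdot\omega}|\kappa_U|\,d\tau d\omega .
\]
As $|x|\to\infty$, the integral tends to $\|\kappa_U\|_1/2$. Hence $\|W_1[U]\|_{\infty\to\infty}\gtrsim\sqrt n$, and (\ref{sup}) follows.

\begin{thebibliography}{99}

\bibitem{A} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa 2 (1975).

\bibitem{B} M. Beceanu, Structure of wave operators for a scaling-critical class of potentials, Amer. J. Math. 136 (2014).

\bibitem{CCV1} F. Cardoso, C. Cuevas, G. Vodev, Dispersive estimates for the Schr\"odinger equation in dimensions four and five, Asymptot. Anal. 62 (2009).

\bibitem{CCV2} F. Cardoso, C. Cuevas, G. Vodev, Dispersive estimates for the Schr\"odinger equation with potentials of critical regularity, Cubo 11 (2009).

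\bibitem{CHHZ} H. Cheng, S. Huang, T. Huang, Q. Zheng, Pointwise estimates for the fundamental solutions of higher order Schr\"odinger equations in odd dimensions II: high dimensional case, preprint (2024).

\bibitem{EGG} M. B. Erdo\u{g}an, M. Goldberg, W. R. Green, Counterexamples to $L^p$ boundedness of wave operators for classical and higher order Schr\"odinger operators, J. Funct. Anal. 285 (2023).

\bibitem{EG1} M. B. Erdo\u{g}an, W. R. Green, Dispersive estimates for the Schr\"odinger equation for $C^{(n-3)/2}$ potentials in odd dimensions, Int. Math. Res. Not. (2010).

\bibitem{EG2} M. B. Erdo\u{g}an, W. R. Green, A note on endpoint $L^p$-continuity of wave operators for classical and higher order Schr\"odinger operators, J. Differential Equations 355 (2023).

\bibitem{FY} D. Finco, K. Yajima, The $L^p$ boundedness of wave operators for Schr\"odinger operators with threshold singularities II. Even dimensional case, J. Math. Sci. Univ. Tokyo 13 (2006).

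\bibitem{GV} M. Goldberg, M. Visan, A counterexample to dispersive estimates for Schr\"odinger operators in higher dimensions, Comm. Math. Phys. 266 (2006).

\bibitem{J} A. Jensen, Spectral properties of Schr\"odinger operators and time-decay of the wave functions. Results in $L^2(\R^m)$, $m\ge5$, Duke Math. J. 47 (1980); Results in $L^2(\R^4)$, J. Math. Anal. Appl. 101 (1984).

\bibitem{JK} A. Jensen, T. Kato, Spectral properties of Schr\"odinger operators and time-decay of the wave functions, Duke Math. J. 46 (1979).

\bibitem{JSS} J.-L. Journ\'e, A. Soffer, C. D. Sogge, Decay estimates for Schr\"odinger operators, Comm. Pure Appl. Math. 44 (1991).

\bibitem{Kl} S. Klainerman, Uniform decay estimates and the Lorentz invariance of the classical wave equation, Comm. Pure Appl. Math. 38 (1985).

\bibitem{KV} L. Koralov, B. Vainberg, Global limit theorem for parabolic equations with a potential, arXiv preprint (2021).

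\bibitem{P} R. E. A. C. Paley, On the lacunary coefficients of power series, Ann. of Math. 34 (1933).

\bibitem{Y} K. Yajima, The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators, J. Math. Soc. Japan 47 (1995).

\end{thebibliography}

\end{document}
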